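\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathrm{S}^2}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathcal{E}}
\calclayout
\begin{document}

\title[Reachable states in ideal MHD]{Reachable states and complete conservation laws for ideal magnetohydrodynamics on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76W05; 35Q35; 35D30; 37K65}
\keywords{magnetohydrodynamics, Casimirs, weak solutions, magnetic reconnection, rearrangements, convex integration}

\begin{abstract}
We determine which states can be reached from a given one in ideal incompressible magnetohydrodynamics (MHD) on the sphere. Two states of finite energy are joined by a weak solution of bounded energy, in any prescribed time, if and only if their angular momenta agree and their magnetic potentials have the same distribution. Angular momentum and the Casimirs $\int f(\theta)$ therefore generate all conserved quantities of this class of solutions. In particular, field lines can reconnect without resistivity, and every state can relax to a dipole in finite time. The main step is kinematic. Any $H^1$ function can be transported to any of its $H^1$ rearrangements in unit time by an incompressible velocity field bounded by an absolute constant, while its Dirichlet energy stays below a fixed multiple of the larger end value.
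\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
An ideal, incompressible, perfectly conducting fluid on the unit sphere $\Sp$ is described by its velocity $v(t,x)$ and its magnetic potential $\theta(t,x)$:
\begin{equation}\label{MHD}
\left\{
\begin{aligned}
&\dot v+\nabla_vv=-\nabla p+\nabla_BB, &&\dv v=0,\\
&\dot\theta+v\cdot\nabla\theta=0, &&B=X_\theta .
\end{aligned}\right.
\end{equation}
Here $p$ is the total pressure, and $X_\theta$ is the Hamiltonian vector field of $\theta$ for the area form $\mu$. The system has a Lie--Poisson structure \cite{MG}. With $\omega$ the vorticity, its Hamiltonian and its two families of Casimirs are
\[
H=\frac12\int_{\Sp}\left(|v|^2+|B|^2\right)\mu,\qquad
\mathcal C_f=\int_{\Sp}f(\theta)\mu,\qquad I_g=\int_{\Sp}\omega g(\theta)\mu .
\]

Such invariants matter because they limit where the fluid can go. This is the motivation for the Casimir preserving discretization of Modin and Roop \cite{MR}, which builds on the work of Zeitlin \cite{Ze}. There $\theta$ is replaced by a matrix in $\mathfrak{su}(N)$ that moves by conjugation. Its only invariant under conjugation is its spectrum, the counterpart of the $\mathcal C_f$. Smooth solutions of \eqref{MHD} are much more constrained. They preserve the measured Reeb graph of $\theta$ \cite{IKM}, so two magnetic islands never merge. Yet in long simulations with the matrix model \cite{MR2} the small scales soon cease to be resolved, and the magnetic potential mixes into a dipole while all discrete Casimirs stay constant. One would like to know which constraints belong to the equations themselves once smoothness is lost.

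For weak solutions of bounded energy, Faraco and Lindberg \cite{FL} proved on the two-dimensional torus that $\int\theta^2$ is conserved; see also \cite{FLS}. They asked whether the initial data even determine the magnetic field. Eyink and Aluie \cite{EA} gave necessary conditions for flux freezing to fail in singular ideal flows, and Constantin and Hu \cite{CH} proved reconnection without resistivity in a different model, with electron inertia. In three dimensions, the regular integral Casimirs of smooth fields are classified in \cite{KPY}, and H\"older continuous solutions that conserve magnetic helicity but not energy or cross-helicity are constructed in \cite{EPP,GS1,GS2}. We are not aware of an earlier description of the set of reachable states.

The aim of this paper is to give that description for \eqref{MHD}, in the energy class of \cite{FL} and with no further assumption on the states. We prove that one state can be reached from another exactly when they have the same angular momentum and the same Casimirs $\mathcal C_f$ (Theorem~\ref{thm:main}). The constraint on the magnetic potential is thus the one that is built into the matrix model.

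Most of the work concerns the second equation in \eqref{MHD}. A function in $H^1$ can have infinitely many islands, nested and wound at all scales, and these must be undone with bounded kinetic and magnetic energy. Diffeomorphisms cannot do this. They preserve the islands, and their group has infinite $L^2$ diameter \cite{ER,BS}. We use two kinds of bounded, discontinuous velocity fields instead. One cuts and rejoins field lines, in the manner of the X-point flows of Petschek \cite{Pe} and Sonnerup \cite{So}. The other slides layers of fluid along each other. We then discretize $\theta$ on a sequence of meshes, keeping its distribution exactly, and realize each Pachner move \cite{Pa} between meshes by such flows. On the coarsest mesh only the distribution of $\theta$ is left. Working through a hierarchy of grids is reminiscent of Shnirelman's bound for the diameter of the volume-preserving group in three dimensions \cite{Sh}, although no Dirichlet energy has to be controlled there.

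The first equation in \eqref{MHD} is then restored by convex integration \cite{DS} with intermittent waves \cite{BV}. We take from Enciso, Pe\~nafiel-Tom\'as, and Peralta-Salas \cite{EPP} the idea of perturbing by volume-preserving diffeomorphisms, and from Giardi and Sz\'ekelyhidi \cite{GS1} that of generating them by a field that oscillates rapidly in time.

Section~\ref{sec:weak} contains the weak formulation and the results. The elementary flows are constructed in section~\ref{sec:elem} and combined in section~\ref{sec:mesh}. Convex integration is carried out in section~\ref{sec:ci}, and the proof is completed in section~\ref{sec:end}.

\section{Weak formulation and reachable states}\label{sec:weak}
A \emph{state} is a pair $(v,\theta)$, where $v\in L^2$ is divergence-free and $\theta\in H^1(\Sp)$ has zero mean. We write $v=X_\psi$, with $X_\psi=(\psi_y,-\psi_x)$ in area-preserving coordinates. The symmetric gradient of a vector field $\xi$ is $\Def\xi$, and $\Pi$ is the $L^2$ projection onto the Killing fields. We call $\Pi v$ the \emph{angular momentum}.

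\begin{definition}
A \emph{weak solution} on $[0,T]$ is a curve of states, weakly continuous in $L^2\times H^1$ and hence of bounded energy, such that
\begin{equation}\label{weak}
\dot\theta+\dv(\theta v)=0,\qquad
\frac{d}{dt}\langle v,\xi\rangle=\langle S,\Def\xi\rangle,\qquad S=v\otimes v-B\otimes B,
\end{equation}
in the sense of distributions, for every smooth divergence-free $\xi$.
\end{definition}

Two functions are \emph{equimeasurable} if they have the same distribution. Equivalently, their Casimirs $\mathcal C_f$ agree for all $f\in C_c^\infty(\mathbb R)$.

\begin{proposition}\label{prop:nec}
Weak solutions conserve $\Pi v$ and the distribution of $\theta$.
\end{proposition}
\begin{proof}
Killing fields satisfy $\Def\xi=0$. Next, $\dot\theta=-v\cdot\nabla\theta$ is integrable, so $\theta\in W^{1,1}$ in space-time. The chain rule gives $\partial_tf(\theta)+\dv(f(\theta)v)=0$.
\end{proof}

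Our main result is the converse.

\begin{theorem}\label{thm:main}
Let $(v_0,\theta_0)$ and $(v_1,\theta_1)$ be states and let $T>0$. There is a weak solution on $[0,T]$ that starts at the first and ends at the second if and only if $\Pi v_0=\Pi v_1$ and $\theta_0,\theta_1$ are equimeasurable.

In that case, for every sufficiently large number $e$, the solution can be chosen so that, outside a closed countable set of times, it is strongly continuous and has energy $H=e$.
\end{theorem}

Let $\theta^*$ be the zonal monotone rearrangement of $\theta$ about the axis of $\Pi v$ (any axis if $\Pi v=0$). The dipole $(\Pi v,\theta^*)$ is zonal, hence stationary. By the P\'olya--Szeg\H o inequality $\|\nabla\theta^*\|_2\le\|\nabla\theta\|_2$ \cite{Ba}, we obtain the following consequence.

\begin{corollary}
A function on the set of states is conserved by all weak solutions if and only if it depends only on $\Pi v$ and the Casimirs $\mathcal C_f$. Every state $(v,\theta)$ can reach the dipole $(\Pi v,\theta^*)$ in any positive time, and it can reach no state of lower energy than this dipole.
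\end{corollary}

\begin{remark}
No regularity of the conserved function is assumed. Neither the cross-helicities $I_g$ nor the Reeb graph survive in the energy class. On the sphere, the uniqueness question of \cite{FL} has a negative answer for every initial state with $B\neq0$.
\end{remark}

\begin{remark}
In general $e$ exceeds the energies of the end states. This cannot be avoided, since a weak solution with smooth data and $H(t)\le H(0)$ agrees with the classical solution while the latter exists. Started at any non-exceptional time, our solutions do satisfy this inequality; see also Remark~\ref{rem:cons}. We do not claim that they are limits of resistive solutions or of the matrix model.
\end{remark}

To state the kinematic result behind Theorem~\ref{thm:main}, we drop the momentum equation.

\begin{definition}
A \emph{motion} on a compact oriented Lipschitz surface $\Sigma$, over a time interval $I$, is a pair
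\[
\psi\in C(I;H^1)\cap C^1(I;L^2),\qquad \theta\in C(I;H^1),\qquad\dot\theta+\dv(\theta X_\psi)=0 .
\]
On $\partial\Sigma$ we require that $\psi=0$ and that $\theta$ is independent of time. The \emph{speed} of the motion is $\|\psi\|_{W^{1,\infty}(I\times\Sigma)}$.
\end{definition}

\begin{theorem}\label{thm:kin}
There is an absolute constant $C$ with the following property. For any equimeasurable $\theta_0,\theta_1\in H^1(\Sp)$ there is a motion over $(0,1)$, of speed at most $C$, such that
\[
\|\nabla\theta(t)\|_2\le C\max\left(\|\nabla\theta_0\|_2,\|\nabla\theta_1\|_2\right),
\]
and such that $\theta(t)\to\theta_j$ in $L^2$ and $X_{\psi(t)}\to0$ in $L^\infty$ as $t\to j$, for $j=0,1$.
\end{theorem}

\section{Elementary motions}\label{sec:elem}
In this section and the next, \emph{energy} means $\int|\nabla\theta|^2$, and a \emph{chart} is a bi-Lipschitz homeomorphism that preserves area and orientation.

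Motions can be reversed, transferred by charts, and extended to a larger surface by leaving the rest of it fixed. They can be concatenated after a change of time whose derivatives vanish at the junctions. Their regularity is preserved under composition with a family of uniformly bi-Lipschitz maps that is Lipschitz in $t$ and whose first derivatives are continuous in $t$ in measure. All families of maps in this section are of that kind.

\subsection{Deformation and reconnection}
A \emph{PL surface} is a compact, connected, oriented, triangulated surface with an area form that is constant on each triangle. The first lemma is a known piecewise linear version of Moser's theorem \cite{HP}. We include a proof because we need its constants.

\begin{lemma}\label{lem:moser}
Two such area forms of equal total area are related by a PL homeomorphism that fixes the boundary pointwise. Its bi-Lipschitz constant depends only on the triangulation and on upper and lower bounds for the areas of the triangles.
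\end{lemma}
\begin{proof}
Represent two adjacent triangles of areas $a,b$ as the kite with vertices $(0,\pm1)$, $(-a,0)$, $(b,0)$. The horizontal axis cuts it into two triangles of area $(a+b)/2$. If $a'+b'=a+b$, map these affinely onto the corresponding halves of the kite for $a',b'$. This preserves area and is affine on the four outer edges. So area can be transferred between neighbours. Now follow the segment between the two vectors of areas in small steps, and perform each step by transfers along a spanning tree of the dual graph.
\end{proof}

In particular, a PL disc has a chart onto a square. It also has one onto a round disc, obtained by sending concentric squares to circles at constant speed.

Fix a PL disc $D$. A \emph{configuration} is a PL disc $X$ of the same area, with an $H^1$ function and a PL identification of $\partial X$ with $\partial D$. A \emph{placement} of $X$ is the function on $D$ obtained from a chart that extends this identification. We write $X\sim X'$ if placements of $X$ and $X'$ are joined by a motion over $[0,1]$.

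All relations $\sim$ in this section are \emph{uniform}: the speed is at most $C$, and the energy is at most $C$ times its initial value. Here $C$ depends only on the triangulations and PL arcs used, on bounds for the areas of the pieces, on the bi-Lipschitz constants of the given charts, and on the constant $L$ in Definition~\ref{def:island}. It does not otherwise depend on the function.

\begin{lemma}\label{lem:zip}
\begin{enumerate}
\item Any two placements of $X$ are joined by a motion.
\item Let two PL arcs in the interior of $X$ start at a common point and be otherwise disjoint. Suppose that they are parametrized so that $\theta$ has the same trace on both. Cut along them, and glue the left side of each to the right side of the other. The resulting configuration $X'$ satisfies $X'\sim X$.
\item If $\theta$ is constant on $\partial X$, then (1) holds for any two charts $X\to D$, whatever their boundary values.
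\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use Alexander's trick. Take $D=[-1,1]^2$. The placements differ by a chart $T$ of $D$ that fixes the boundary, and we extend $T$ by the identity. The maps $T_t(x)=tT(x/t)$ are uniformly bi-Lipschitz, preserve area, and are Lipschitz in $t$. Their velocity is $U(x/t)$, where $U=(T-DT\cdot x)\circ T^{-1}$ is bounded, divergence-free, and supported in $D$. Write $U=X_\Psi$ with $\Psi=0$ outside $D$. Then $\psi=t\Psi(x/t)$ and $\theta\circ T_t^{-1}$ form the required motion.

(2) By the PL Schoenflies theorem and Lemma~\ref{lem:moser}, applied to the cut surface, we may assume that the arcs are $a\mapsto(\pm a,0)$, $0\le a\le\frac12$. Lemma~\ref{lem:moser} also gives a PL chart $T$ from $D$ cut along this horizontal segment to $D$ cut along the vertical segment $\{0\}\times[-\frac12,\frac12]$, which fixes $\partial D$ and satisfies
\[
T(a,0^\pm)=\left(0^{\operatorname{sign}a},\pm\left(\tfrac12-|a|\right)\right).
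\]
Define $T_t$ as before. Since $\theta(a,0)$ is even in $a$, the traces of $\theta\circ T_t^{-1}$ on the two sides of the vertical cut agree. Hence this function is in $H^1(D)$. For $x$ off the horizontal axis, $T_t(x)$ is Lipschitz in $t$. The argument in (1) therefore applies, and at $t=1$ it gives a placement of $X'$.

(3) Take $D$ round, with area-preserving coordinates $x\in\mathbb R/2\pi\mathbb Z$, $y\ge0$ near the boundary $y=0$. By linear interpolation with the identity, a bi-Lipschitz circle map is a product of boundedly many maps $x+k(x)$ with $k$ small in $W^{1,\infty}$. For such a map, take a cutoff $\chi$ equal to one near zero and put
\[
G(x,\bar y)=\chi(\bar y)\int_0^{\bar y}k(x+r)\,dr,\qquad y=\bar y+tG_x,\qquad \bar x=x+tG_{\bar y}.
\]
Since $G$ is small in $W^{2,\infty}$, this defines charts $(x,y)\mapsto(\bar x,\bar y)$ with boundary values $x+tk(x)$. Their stream function is $G$, which vanishes on the boundary. These motions make the boundary values of the two charts agree, and then (1) applies.
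\end{proof}

Let $Z$ be a PL sphere with an $H^1$ function. Suppose that an arc $\gamma$ in the interior of $X$ and an arc $\gamma'$ in $Z$ carry the same trace. Cutting along both and gluing crosswise, as in (2), gives a disc $X\#_\gamma Z$. We say that $Z$ is \emph{attached along} $\gamma$.

\begin{lemma}\label{lem:slide}
\begin{enumerate}
\item \emph{(Sliding.)} Restricting $\gamma,\gamma'$ to a subinterval does not change the class of $X\#_\gamma Z$. The same is true of passing from $\gamma_1,\gamma_1'$ to $\gamma_2,\gamma_2'$, if $\gamma_1,\gamma_2$ leave a common point in different directions and so do $\gamma_1',\gamma_2'$.
\item \emph{(Exchange.)} Let $P\subset\operatorname{int}X$ and $P'\subset Z$ be polygons whose oriented boundaries carry the same trace, and let $\gamma_1\ne\gamma_2$ be two of their sides. If $X',Z'$ are obtained by exchanging $P$ and $P'$, then $X\#_{\gamma_1}Z\sim X'\#_{\gamma_2}Z'$.
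\end{enumerate}
\end{lemma}
\begin{proof}
In the sum along the shorter arcs, the unused parts of $\gamma$ and $\gamma'$ at either end start at a common point, so Lemma~\ref{lem:zip}(2) applies. For the second assertion, join short initial pieces of $\gamma_1$ and $\gamma_2$ into one arc, and do the same in $Z$.

For (2), lengthen $\gamma_1$ until it covers all of $\partial P$ except $\gamma_2$. Along this arc $P'$ is now glued to $X\setminus P$, and $P$ to $Z\setminus P'$. Along $\gamma_2$ the original gluings remain. This surface is $X'\#_{\gamma_2}Z'$.
\end{proof}

\subsection{Sliding layers}
Fix a nondecreasing, locally absolutely continuous $F\colon(0,1)\to\mathbb R$. We describe a function by its level curves, writing $\theta(x,W(x,s))=F(s)$, where $W$ is uniformly Lipschitz in $x$, and monotone and absolutely continuous in $s$. Then $\theta_y=F'/W_s$, $\theta_x=-W_x\theta_y$, and
\begin{equation}\label{energy}
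\iint|\nabla\theta|^2\,dx\,dy=\iint\left(1+W_x^2\right)\frac{F'(s)^2}{|W_s|}\,dx\,ds .
\end{equation}
The integral runs over the pairs $(x,s)$ that describe points of the domain, and $0/0=0$. If it is finite, then $\theta$ is well defined and belongs to $H^1$. Indeed, the inequality
\[
|F(s')-F(s)|^2\le|W(x,s')-W(x,s)|\int_s^{s'}\frac{F'^2}{|W_s|}
\]
gives absolute continuity in $y$, and the Lipschitz bound on the level curves gives $|\theta_x|\le C|\theta_y|$.

Consider layers $w^\alpha(x,s)\ge0$, $c\le s\le1$, with the regularity just described, nonincreasing in $s$ and vanishing at $s=1$. The variable $x$ lies on a circle, or the layers have a common compact support in $x$. The index $\alpha$ is a horizontal velocity, distributed according to a finite measure $d\alpha$ of bounded support. We translate the layers and add their thicknesses:
\begin{equation}\label{layers}
W(x,s,t)=\int w^\alpha(x-\alpha t,s)\,d\alpha,\qquad J(x,s,t)=\int\alpha\,w^\alpha(x-\alpha t,s)\,d\alpha .
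\end{equation}

\begin{lemma}\label{lem:layers}
The formula $\psi(x,W,t)=J$ defines a Lipschitz function on $0\le y\le W(x,c,t)$, with
\[
|\psi_y|\le\max|\alpha|,\qquad|\psi_x|+|\psi_t|\le C\int|w^\alpha_x(x-\alpha t,s)|\,d\alpha\quad\text{at }y=W(x,s,t).
\]
Its first derivatives, extended by zero, are continuous in $t$ with values in $L^2$. Each set $\{y<W(x,s,t)\}$ is transported by $X_\psi$.
\end{lemma}
\begin{proof}
Monotonicity gives $|J(s)-J(s')|\le\max|\alpha|\,|W(s)-W(s')|$. So $\psi$ is well defined and Lipschitz in $y$. It is Lipschitz in $(x,t)$ because $W$ and $J$ are. The bounds follow from
\[
\psi_y=J_s/W_s,\qquad\psi_x=J_x-\psi_yW_x,\qquad\psi_t=J_t-\psi_yW_t .
\]
The substitution $y=W$ turns the squared $L^2$ norms of these bounded functions, and their pairings with continuous functions, into integrals against $|W_s|\,dx\,ds$. These integrals are continuous in $t$, since translations are continuous in $L^1$. Finally, $W_t+\partial_x[\psi(x,W,t)]=W_t+J_x=0$, which is the transport equation for the indicator function of $\{y<W\}$.
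\end{proof}

\subsection{Merging of islands}
On a round disc, let $x$ be the polar angle and $y=r^2/2$. In these coordinates the factor $1+W_x^2$ in \eqref{energy} becomes $2W+W_x^2/(2W)$.

\begin{definition}\label{def:island}
A \emph{positive island with base} $c\in(0,1)$ is a disc with an $H^1$ function that, in a chart onto a round disc, satisfies $\theta(x,w(x,s))=F(s)$ wherever $w>0$. Here $w$ is a layer as above, $y=w(x,c)$ is the boundary circle, and $|w_x|\le Lw$. The \emph{content} of the island is the measure $m$ on $[c,1]$ with $m[s,1]=\int w(x,s)\,dx$. The island is \emph{round} if $w_x=0$. \emph{Negative islands} are defined in the same way on $[0,c]$.
\end{definition}

The \emph{sum} of two discs with boundary value $F(c)$ is obtained by gluing them along a boundary arc. By Lemmas~\ref{lem:moser} and~\ref{lem:zip}(3), this operation is well defined, commutative, and associative up to $\sim$.

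For a measure $m$ on $[0,1]$ with density $m'$, the \emph{reservoir} with base $c$ and content $m$ is the sum of the round islands with contents $m|_{[0,c]}$ and $m|_{[c,1]}$. On their round discs, the two islands have total energy $4\pi\E_c(m)$, where
\begin{equation}\label{Ec}
\E_c(m)=\int_0^c\frac{m[0,s]}{m'(s)}F'(s)^2\,ds+\int_c^1\frac{m[s,1]}{m'(s)}F'(s)^2\,ds .
\end{equation}

\begin{proposition}\label{prop:merge}
A finite sum of islands with base $c$, in which both signs occur, is equivalent to the reservoir with the same total content.
\end{proposition}
\begin{proof}
We first make an island round. Use \eqref{layers} with $w^\alpha=w$ and with $d\alpha$ the uniform probability measure on $[0,2\pi]$. At $t=1$ the island is round, and its content is unchanged. Lemma~\ref{lem:layers} gives $|\psi_y|\le C$ and $|\psi_x|+|\psi_t|\le Cy$, so $\psi$ is Lipschitz on the disc. It is constant on the boundary, and we subtract that constant.

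We have $|W_x|\le LW$, so $W$ is comparable to $m[s,1]$. By Jensen's inequality, the energy integrand is at most
\[
C\,m[s,1]\,F'(s)^2\int\frac{d\alpha}{|w_s(x-\alpha t,s)|}.
\]
This majorant is continuous in $t$ with values in $L^1$, and its integral is comparable to the initial energy. The integrand itself is continuous in measure. Hence the energy is bounded and continuous in $t$, which gives $\theta\in C([0,1];H^1)$.

Next we merge two round positive islands with contents $m_\pm$ and areas $A_\pm$. Define $r_\pm(s)$ by $A_\pm r_\pm(s)^2=m_\pm[s,1]$. For $|x|\le4$ and $0\le t\le1$, use the two layers
\[
W(x,s,t)=\sum_\pm\frac{A_\pm}2\Big(r_\pm(s)-|x\mp2(1-t)|\Big)_+ .
\]
Reflect in $y=0$, with $\theta$ even and $\psi$ odd. At $t=0$ this gives the two islands, with diamonds as level curves. Where $W>0$, one of the two terms is positive, and $|W_s|\ge A_\pm|r_\pm'|/2$ for that term. The integrand in \eqref{energy} is therefore dominated by a sum of translates of two functions, whose integrals are at most $C\int r_\pm F'^2/|r_\pm'|$. These numbers are comparable to the energies of the islands. Boundedness and continuity of the energy follow as before.

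It remains to put this motion in a fixed disc. Write $W_0,J_0$ for the values of $W,J$ at $s=c$. Shift the picture vertically by $W_0$, which adds $J_0$ to the stream function. At least one other island is present. Represent the sum of all the others on a rectangle $[-4,4]\times[0,h]$, shift it vertically by $2W_0$, and give it the stream function $2J_0$. The union is the region $0\le y\le d(x,t)$, where $d=2W_0+h$. The chart
\[
(x,y)\longmapsto\left(\int_{-4}^xd(x',t)\,dx',\ \frac{y}{d(x,t)}\right)
\]
maps it onto a fixed rectangle. In these coordinates the stream function is $\psi-2J_0y/d$, which vanishes on the boundary.

At $t=1$, before the shifts, the level curves $|y|=W$ are monotone in each quadrant, with slopes bounded above and away from zero in absolute value. They are thus uniformly transverse to the rays from the origin, and the outermost one is a diamond. So they form one island, with content $m_++m_-$ and controlled $L$. Make it round and repeat. Negative islands are treated in the same way.
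\end{proof}

\section{Spatial discretization with exact Casimirs}\label{sec:mesh}
Fix $\theta\in H^1(\Sp)$, and let $F$ be its increasing rearrangement on $(0,1)$. It is locally absolutely continuous by the P\'olya--Szeg\H o inequality. By Ryff's theorem \cite{Ry}, $\theta=F\circ\sigma$ for a measurable function $\sigma$ that is uniformly distributed on $[0,1]$. We record distributions in terms of $\sigma$, so that all measures below have bounded densities. Put
\[
\E(m)=\int_0^1\frac{\min(m[0,s],m[s,1])}{m'(s)}F'(s)^2\,ds .
\]

\begin{lemma}\label{lem:PS}
If $m$ is the distribution of $\sigma$ on a domain $U$, then $\E(m)\le C\int_U|\nabla\theta|^2$, where $C$ is the constant in the relative isoperimetric inequality of $U$.
\end{lemma}
\begin{proof}
Let $a(z)$ and $P(z)$ be the area and the relative perimeter of $\{\theta>z\}\cap U$. The substitution $z=F(s)$ gives $\E(m)=\int\min(a,|U|-a)\,|a'|^{-1}dz$. For almost every $z$, the isoperimetric inequality, the coarea formula, and the Cauchy--Schwarz inequality give
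\[
\min(a,|U|-a)\le CP^2\le C|a'|\int_{\{\theta=z\}\cap U}|\nabla\theta| .
\]
Now integrate in $z$.
\end{proof}

\subsection{Labelled triangles}
A \emph{label} $i$ consists of a probability measure $\nu_i$ on $[0,1]$ with $\E(\nu_i)<\infty$, and a \emph{colour} $n\in\{0,\dots,6\}$. Set $r_i=\frac13+\frac n{18}$ and $\rho_i(s)=\nu_i[0,s]$. Let $c_i$ be the least solution of $\rho_i(c_i)=r_i$. Labels that are used together will satisfy
\begin{equation}\label{close}
\|\rho_i-\rho_j\|_\infty\le\varepsilon
\end{equation}
for a small absolute constant $\varepsilon$.

A \emph{labelled triangle} has a label at each vertex. Labels may be repeated, but the three are not all equal, and different labels have different colours. In barycentric coordinates $\lambda$, the triangle carries the function $F\circ\hat\sigma$, where
\begin{equation}\label{rule}
\hat\sigma=\inf\{s:\rho_\lambda(s)\ge g\},\qquad g=\sum\lambda_ir_i,\qquad\rho_\lambda=\sum\lambda_i\rho_i .
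\end{equation}
Its \emph{content} is the distribution of $\hat\sigma$.

\begin{lemma}\label{lem:tri}
The function $F\circ\hat\sigma$ is continuous, its trace on an edge depends only on the labels of that edge, and its energy is at most $C\sum\E(\nu_i)$. If the triangle has area $a$, its content is at most $Ca\sum\nu_i$. The same bounds hold on an edge with two different labels.
\end{lemma}
\begin{proof}
We have $\{\hat\sigma>s\}=\{g>\rho_\lambda(s)\}$. The gradient of the affine function $g-\rho_\lambda(s)$ differs from $\nabla g\neq0$ by $O(\varepsilon)$. With $y$ in the direction of $\nabla g$, the level curves are therefore segments $y=W(x,s)$ satisfying
\[
|W_x|\le1,\qquad C^{-1}\min_i\rho_i'(s)\le W_s\le C\max_i\rho_i'(s).
\]
They meet the triangle only if all $\rho_i(s)$ lie in $[\frac14,\frac34]$. The bounds now follow from \eqref{energy} and its one-dimensional version. If $\rho_\lambda=g$ on an interval of levels, then some $\rho_i$ is constant there. So is $F$, because $\E(\nu_i)<\infty$. This gives continuity.
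\end{proof}

A \emph{dipole} is a PL sphere that is cut by a circle, its \emph{equator}, into a positive and a negative island with the same base. When it is slit along an arc of the equator, it becomes the sum of these islands. In this way a reservoir can be attached along any arc on which the function equals $F(c)$.

Let $e$ be an edge with labels $i,j$ of colours between $1$ and $5$, and with $r_i<r_j$. Its \emph{carrier} $A_e$ is the following sphere, made of labelled triangles. Take the cylinder $e\times\mathrm S^1$, where the circle has three edges. Close it at the end $i$ by a cone whose apex has measure $\nu_i$ and colour $0$. Close it at the end $j$ by a cone whose apex has measure $\nu_j$ and colour $6$. The function on $A_e$ is independent of the angle. Hence $A_e$ is a dipole in two ways, with base $c_i$ or $c_j$, and its two equators are the ends of the cylinder.

\subsection{Local changes of the mesh}
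A \emph{filled mesh} is a simplicial triangulation with triangles of area between $\frac12$ and $4$, together with the following data:
\begin{itemize}
\item a label of colour $1,2,3$, or $4$ at each vertex, with different colours at adjacent vertices;
\item a measure $m_\Delta$ of mass $|\Delta|$ for each triangle $\Delta$.
\end{itemize}
Given a small $\delta>0$, a filled mesh defines a function as follows. For each $\Delta$, take the labelled triangle with the labels of $\Delta$. Slit the carrier of one of its sides along a copy of that side, and glue it on along one of the two cut edges. Give each of these labelled triangles the area $\delta|\Delta|$. Attach a reservoir along an arc of an equator of the carrier, with content chosen to make the total content $m_\Delta$. Place the resulting disc in $\Delta$ by Lemma~\ref{lem:moser}, affinely on the three sides. The traces from neighbouring triangles agree.

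\begin{proposition}\label{prop:local}
Let a disc $D_0$ lie in the interior of a PL disc $D$. Consider two filled meshes on $D_0$ that agree on its boundary and have the same total content. Suppose that all their labels satisfy \eqref{close}, and that
\begin{equation}\label{budget}
m_\Delta\ge\beta\nu_i
\end{equation}
for some $\beta>0$ and all their triangles $\Delta$ and labels $i$. Extend both functions to $D$ by the same $H^1$ function $\tilde\theta$.

If $\delta$ is small enough, the two functions are joined by a motion in $D$ of speed at most $C$ and energy at most
\begin{equation}\label{localbound}
C\Big(\sum_i\E(\nu_i)+\sum_\Delta\E(m_\Delta)+\int_{D\setminus D_0}|\nabla\tilde\theta|^2\Big).
\end{equation}
The threshold for $\delta$ depends only on $\beta$ and the triangulations, and $C$ depends only on these and $\delta$.
\end{proposition}

\begin{proof}
We describe a finite sequence of operations from section~\ref{sec:elem}. Its combinatorics depends only on the coloured triangulations. Every labelled triangle that we create has area $\delta$.

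Let us check the bounds first. At each stage, the content $m$ of a reservoir is a sum of some of the $m_\Delta$, minus the content of boundedly many labelled triangles. By Lemma~\ref{lem:tri} and \eqref{budget}, the subtracted measure is at most half of the sum when $\delta$ is small. In particular, $m\ge\beta\nu_i/2$ for every $i$, so both islands of the reservoir have area at least $\beta/6$. Likewise, $m_\Delta$ has mass at least $\beta/3$ on either side of $c_i$, which gives $\E_{c_i}(m_\Delta)\le C\E(m_\Delta)$. The functional \eqref{Ec} is subadditive, and it increases by at most a factor $2$ when at most half of a measure is removed. Thus all areas are bounded above and below, and all reservoirs and labelled triangles have energy bounded by \eqref{localbound}.

We say that a reservoir is \emph{at the vertex} $p$ if its carrier is attached along an edge ending at $p$, and the reservoir lies on the equator through $p$. Let $i$ be the label of $p$.

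\emph{Step 1: absorption and emission of dipoles.} Let the reservoir be at $p$. Let $Z$ be a dipole with base $c_i$, attached along an edge that starts at $p$ and, in $Z$, on the equator. By Lemma~\ref{lem:slide}(1) we slide the attachment onto the equators of $Z$ and of the carrier, and then onto the boundary of the reservoir. Proposition~\ref{prop:merge} now absorbs $Z$. The same applies to a dipole attached along another level circle through $p$. Reversing the motion emits $Z$.

\emph{Step 2: turning.} Let the carrier be $A_e$, and let $e'$ be another edge at $p$. Emit $A_{e'}$, attached along $e'$. Slide the reservoir through $p$ from the equator of $A_e$ to that of $A_{e'}$. Then absorb $A_e$.

\emph{Step 3: crossing an edge.} Let $e$ have labels $i,j$ with $r_i<r_j$, and let the reservoir have content $m$. Put $I=[c_i,c_j]$, and let $\kappa$ be the distribution of $\hat\sigma$ on $e$, parametrized by $[0,1]$. This is a probability measure on $I$, and $\kappa\le Cm$ by Lemma~\ref{lem:tri}. Choose a Lipschitz function $b$ of zero mean on the circle, with $b(0)=1$ and $-b_0\le b\le1$. If $b_0>0$ is small, then
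\[
m_x=m+b(x)\big(m(I)\kappa-m|_I\big)\ge C^{-1}\kappa .
\]
Take a round sphere whose area is the mass of $m$. On the meridian of longitude $x$, let $\hat\sigma$ be increasing, with distribution proportional to $m_x$ with respect to the height coordinate.

This sphere has content $m$. Its level curves for $c_i$ and $c_j$ are parallels, and the two caps are round islands. The level curves in between are uniformly Lipschitz graphs, and that band has energy at most $C\int_IF'^2/\kappa'\le C(\E(\nu_i)+\E(\nu_j))$. So the sphere is a dipole for both bases. Its meridian $x=0$ contains an affine copy of $e$.

Replace the reservoir at the end $i$ by this dipole, using Proposition~\ref{prop:merge}. Slide the attachment along that meridian and an uncut copy of $e$ in $A_e$, and then onto the upper equators. Proposition~\ref{prop:merge} turns the dipole into a reservoir with base $c_j$. By Steps 2 and 3, a reservoir can travel along any edge path.

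\emph{Step 4: absorption of simple spheres.} Call $Z$ \emph{simple} if it is the boundary of a tetrahedron or the double of a triangle, labelled with distinct colours between $1$ and $5$. Let $Z$ be attached along an edge $e=pq$, where $p$ has the lowest or the highest colour in $Z$. We claim that $Z$ can be absorbed. By symmetry, assume that $p$ has the lowest colour.

Bring the reservoir to $p$, with its carrier outside $Z$. Let $Y$ be the double cone over a circle with label $i$, where one apex has the label of $q$ and the other has measure $\nu_i$ and colour $0$. Emit the dipole $Y$ along $e$, next to $Z$. Together they form a sphere $Z\#_eY$ attached along $e$. By Step 1 it suffices to show that this sphere is a dipole, that is, that the disc above the equator of $Y$ is an island.

On this disc, the function $g$ in \eqref{rule} is constant on the boundary and nonconstant on each interior edge. It has one maximum point, and all its other level sets are circles. Let $\tau$ be the time along the flow of $X_g$, counted from a monotone edge path, and let $P(g)$ be the period. Both are continuous and piecewise affine on the disc cut along that path. The period is positive except at the maximum, where it vanishes linearly. Hence the action--angle map
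\[
(x,y)=\left(\pm\frac{2\pi\tau}{P(g)},\ \frac1{2\pi}\int_g^{\max g}P\right)
\]
is a chart onto a round disc. After scaling that disc to radius one, $g$ is a function of the radius with derivative between two negative absolute constants, while $\rho_\lambda(s)$ is $C\varepsilon$-Lipschitz with $C$ absolute. For small $\varepsilon$, the sets $\{g>\rho_\lambda(s)\}$ therefore have the form $\{y<w(x,s)\}$, with $|w_x|\le w$ and with $w$ Lipschitz in $s$. This proves the claim and fixes $\varepsilon$.

\emph{Step 5: Pachner moves.} Such a move replaces a polygon $P$, made of one, two, or three faces of a simple tetrahedron $Z$, by the polygon $P'$ made of the other faces. By reversibility we may assume that $P$ has one or two faces.

The boundary of $P$ contains at least three vertices, so one of its edges ends at the lowest or the highest vertex of $Z$. Keeping the carrier outside $P$, emit $Z$ along that edge by reversing Step 4. Exchange $P$ and $P'$ by Lemma~\ref{lem:slide}(2). The move is now performed, and the attached sphere has become the double of $P$.

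If $P$ has two faces, its double is the sum of their doubles along the common edge. Every edge of a triangle ends at its lowest or highest vertex. So Step 4 absorbs the doubled triangles, the outer one first.

\emph{Step 6: a normal form.} Bring all reservoirs to one vertex. By Step 1, one of them absorbs the others and their carriers. Choose a label $o$ of colour $5$ whose measure is one of the $\nu_i$.

Every triangulated disc is shellable: its triangles can be ordered so that each, after the first, meets the union of its predecessors in one edge or two. In this order, perform the Pachner moves given by the tetrahedra with base $\Delta$ and apex $o$. After each move, the triangles treated so far have been replaced by the cone from $o$ over the boundary of their union. We end with the cone over $\partial D_0$. Finally, move the reservoir to a new carrier on a fixed boundary edge. Its content is determined by the total content, so both filled meshes lead to the same configuration.
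\end{proof}

\subsection{From the finest scale to the coarsest}

\begin{proof}[Proof of Theorem~\ref{thm:kin}]
Identify $\Sp$ with the surface of a regular octahedron by a chart. For example, project each half of the octahedron onto a square, map that to a round disc, and use Lambert's projection. Let $\mathcal T_k$ be the $k$-th midpoint subdivision, and put $\ell=2^{-k}$. Give the three pairs of opposite vertices of $\mathcal T_0$ the colours $1,2,3$. Give each new midpoint the one among these that is missing from its edge. Adjacent vertices then have different colours.

Let $E_k$ be the operator that averages over each triangle of $\mathcal T_k$. For $n=1,2,3$, pair the triangles across their edges opposite to the colour $n$, and let $A_{k,n}$ average over each pair. Put $P_k=A_{k,1}A_{k,2}A_{k,3}$. These operators also act on fields of probability measures, such as the field of Dirac masses $\delta_{\sigma(x)}$. A field of measures assigns to each triangle a content, namely its integral. For integers $n_0,n_1$ to be chosen, let $\theta^{(k)}$ be the function of the filled mesh on $\mathcal T_k$ with these data:
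\begin{itemize}
\item the measure at a vertex is the normalized distribution of $\sigma$ on the spherical cap of radius $n_0\ell$ about it (all of $\Sp$ if $n_0\ell\ge\pi$);
\item the contents are given by the field $m_k=P_k^{n_1}E_k\delta_\sigma$.
\end{itemize}

We pass from $\theta^{(k)}$ to $\theta^{(k-1)}$ in three phases. Areas are rescaled so that the triangles of $\mathcal T_k$ have area one.

\emph{Contents.} Split $m_k$ into two equal halves. In one half, remove the factors of $P_k^{n_1}$ one at a time, apply $E_{k-1}$, and then apply the factors of $P_{k-1}^{n_1}$ one at a time. Do the same with the other half. Each step only redistributes content within the discs of a tiling, and the result is $m_{k-1}$.

\emph{Labels.} Increase the radii from $n_0\ell$ to $2n_0\ell$ in steps of $\ell$, for one colour at a time. The stars of the vertices of one colour form a tiling.

\emph{Mesh.} In each triangle of $\mathcal T_{k-1}$, replace the four small triangles by the cone over its boundary. The apex is the barycentre, with colour $4$ and the cap of radius $2n_0\ell$. In each quadrilateral spanned by a coarse edge and the two adjacent barycentres, remove the midpoint of that edge. Then remove the barycentres.

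We check the hypotheses of Proposition~\ref{prop:local} in each tile. The centres and radii of its caps differ by $O(\ell)$, so their normalized area measures differ by $O(1/n_0)$ in total variation. Choose $n_0>\pi$ so that \eqref{close} holds. The matrix $P_k^{n_1}$ has entries at least $2^{-3n_1}$ between triangles at distance at most $n_1$ in the dual graph. At every step, the field of contents dominates $m_k/2$ or $m_{k-1}/2$. For large $n_1$ this gives \eqref{budget}, with an absolute $\beta$. Up to scaling, only finitely many tiles $D_0$ and neighbourhoods $D$ are needed, so we can fix an absolute $\delta$.

Every content that occurs is the distribution of $\sigma$ for a weight that lies between two positive constants on an edge-connected union of boundedly many nearby triangles, and vanishes elsewhere. Up to scaling there are finitely many such unions. The caps also have uniform isoperimetric constants, since only finitely many radii above $\pi/2$ occur. By Lemma~\ref{lem:PS} and bounded overlap, the sum of \eqref{localbound} over a tiling is at most $C\|\nabla\theta\|_2^2$.

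Split each tiling into boundedly many families with disjoint neighbourhoods $D$, and run the motions of a family simultaneously. The total number of rounds is bounded independently of $k$. In the original units, we get a motion from $\theta^{(k)}$ to $\theta^{(k-1)}$ in unit time, with
\[
|\nabla\psi|\le C\ell,\qquad|\psi|+|\dot\psi|\le C\ell^2,
\]
and with energy at most $C\|\nabla\theta\|_2^2$. Run it in time $\sqrt\ell$ instead. Then $|\nabla\psi|\le C\sqrt\ell$ and $|\psi|+|\dot\psi|\le C\ell$, and the durations are summable over $k$.

The choice of contents gives $E_k\theta^{(k)}=P_k^{n_1}E_k\theta$. This tends to $\theta$ in $L^2$, because the operators are contractions that average over distances $O(\ell)$. By the Poincar\'e inequality, $\theta^{(k)}\to\theta$ in $L^2$. The same holds at intermediate times, by the bounds on velocity and energy. We have thus joined $\theta$ to $\theta^{(0)}$ in a finite absolute time.

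For $k=0$ every cap is the whole sphere. The dual graph is a cube, and $P_0$ is the global mean. Hence $\theta^{(0)}$ depends only on $F$. Apply the construction to $\theta_0$ and $\theta_1$, reverse the second motion, concatenate, and rescale time.
\end{proof}

\section{From motions to weak solutions}\label{sec:ci}
From now on, energy again means $H$. Let $\mathcal V$ be the space of smooth divergence-free fields with $\Pi\xi=0$. For a distributional vector field $f$, define a symmetric tensor $\mathcal Rf=\Def X_u$ by
\[
\langle\mathcal Rf,\Def\xi\rangle=\langle f,\xi\rangle,\qquad\xi\in\mathcal V .
\]
This amounts to inverting $\Delta(\Delta+2)$ on the spherical harmonics of degree at least two. By elliptic regularity, $\mathcal R\colon W^{-1,p}\to L^p$ is bounded for $1<p<\infty$.

\begin{definition}
A \emph{relaxed solution} on $[0,T]$ is a weakly continuous curve of states that is a motion over $(0,T)$, together with a symmetric tensor $R$, bounded and continuous from $(0,T)$ to $L^1$, such that
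\[
\frac d{dt}\langle v,\xi\rangle=\langle S+R,\Def\xi\rangle,\qquad\xi\in\mathcal V .
\]
It is a \emph{subsolution} if, in addition, $\Pi v$ is constant.
\end{definition}

If $\|\dot\psi\|_2$ is bounded, one can take $R=\mathcal R\dot v-S$. Scalar multiples of the identity tensor can be added to $R$ freely. We use the operator norm for $|R|$.

\subsection{Fast shear waves}

\begin{lemma}\label{lem:wave}
Consider a relaxed solution, area-preserving local coordinates $(x_1,x_2)$, and a smooth function $a(t,x)$ with compact support in the product of $(0,T)$ and the coordinate patch. For every $\eta>0$ there is a relaxed solution $(\tilde v,\tilde\theta,\tilde R)$, unchanged near $t=0$ and $t=T$, such that at all times
\[
\|\tilde\psi-\psi\|_2+\|\tilde\theta-\theta\|_{H^1}+\|\tilde R-R+a^2\partial_1\otimes\partial_1\|_1+\Big|\tilde H-H-\tfrac12\|a\partial_1\|_2^2\Big|<\eta .
\]
\end{lemma}
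\begin{proof}
Let $G$ be smooth and periodic, and suppose that $h=G''$ has mean square one. Put $\zeta=\lambda(x_2+ct)$. We shall choose first $c$ large, then $h$ with small $L^{3/2}$ norm, and finally $\lambda$ large.

For fixed $t$, let $\varphi^s$ be the Hamiltonian flow of $\Gamma=aG(\zeta)/(c\lambda^2)$, and put $\varphi=\varphi^1$. The isotopy $t\mapsto\varphi$ has stream function $\Psi=\int_0^1\dot\Gamma\circ\varphi^{-s}ds$. Hence
\[
\tilde\theta=\theta\circ\varphi^{-1},\qquad\tilde\psi=\psi\circ\varphi^{-1}+\Psi
\]
is a motion. Along $\varphi^s$ we have $d\zeta/ds=-G(\zeta)\partial_1a/(c\lambda)$. If $\zeta$ is treated as an independent variable, the flow equations depend smoothly on $1/\lambda$. Therefore
\[
\varphi^{\pm1}=x\pm\frac{aG'(\zeta)}{c\lambda}\partial_1+\frac{r_\pm}{\lambda^2},\qquad
\Psi=\frac{aG'(\zeta)}\lambda+\frac r{\lambda^2},
\]
where the remainders are smooth in $(t,x,\zeta,1/\lambda)$ and periodic in $\zeta$.

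On the time support of $a$, the fields $v,B,\dot\psi$ range over compact subsets of $L^2$. Consequently the following limits as $\lambda\to\infty$ are uniform in $t$. Composition with $\varphi^{-1}$ changes these fields by $o(1)$ in $L^2$. In integrals, a periodic function of $\zeta$ may be replaced by its mean. Since $D\varphi-\mathrm{Id}=c^{-1}ah(\zeta)\,\partial_1\otimes dx_2+O(1/\lambda)$, we obtain, with $w=ah(\zeta)\partial_1$,
\[
\|\tilde B-B\|_2+\|\tilde v-v-w\|_2\le C/c+o(1),\qquad\|v\otimes w\|_1\le C\|h\|_{3/2}+o(1),
\]
where $C$ is independent of $c$ and $h$. Also $\tilde\psi\to\psi$ in $L^2$, and
\[
\partial_t(\tilde\psi-\psi)=ah(\zeta)(c-\partial_1\psi)+o(1)\quad\text{in }L^2 .
\]
It follows that $\|\mathcal R\partial_t(\tilde v-v)\|_1\le Cc\|h\|_{3/2}+o(1)$.

Write $w\otimes w=a^2\partial_1\otimes\partial_1+N$. Since $\partial_1\zeta=0$, we have
\[
\dv N=\left(h(\zeta)^2-1\right)\dv(a^2\partial_1\otimes\partial_1).
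\]
This is bounded and tends weakly to zero, so $\mathcal R\dv N\to0$ in $L^2$. The tensor $N+\mathcal R\dv N$ pairs to zero with $\Def\xi$ for $\xi\in\mathcal V$. We may thus take
\[
\tilde R=R-a^2\partial_1\otimes\partial_1+(S+w\otimes w-\tilde S)+\mathcal R\dv N+\mathcal R\partial_t(\tilde v-v).
\]
With the stated order of choices, the last three terms are small in $L^1$. The estimate for the energy follows from $\|w\|_2\to\|a\partial_1\|_2$.
\end{proof}

\subsection{Angular momentum and iteration}
Given a motion and a Killing field $K$, define rotations $\varrho(t)$ and a new motion by
\begin{equation}\label{rot}
\dot\varrho\varrho^{-1}=Z=K-\varrho_*\Pi v,\quad\varrho(0)=\mathrm{id},\qquad
\tilde v=Z+\varrho_*v,\quad\tilde\theta=\theta\circ\varrho^{-1}.
\end{equation}
Then $\Pi\tilde v=K$. For a relaxed solution and $\xi\in\mathcal V$, we have
\[
\frac d{dt}\langle\tilde v,\xi\rangle=\langle\varrho_*(S+R),\Def\xi\rangle+\langle\varrho_*v,L_Z\xi\rangle .
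\]
Representing the last term by means of $\mathcal R$, we obtain a subsolution with
\begin{equation}\label{roterr}
\|\tilde R-\varrho_*R\|_1+|\tilde H-H|\le C\|Z\|_2\left(\|Z\|_2+\|v\|_2\right).
\end{equation}
If $\Pi v$ is uniformly close to $K$, then $\varrho$ is uniformly close to the identity and $Z$ is uniformly small.

\begin{proposition}\label{prop:real}
Let $(\bar v,\bar\theta,\bar R)$ be a subsolution such that $\bar v(T)=K$ is a Killing field. Let $e>\sup_{(0,T)}(\bar H+2\|\bar R\|_1)$ and $\eta>0$, and let $I\subset(0,T)$ be compact. Then there is a weak solution with the same initial state, such that:
\begin{itemize}
\item it is strongly continuous with energy $e$ on $(0,T)$;
\item $\|\theta-\bar\theta\|_{H^1}<\eta$ on $I$;
\item its final state is $(K,\bar\theta(T)\circ\varrho^{-1})$, for a rotation $\varrho$ within $\eta$ of the identity.
\end{itemize}
\end{proposition}
\begin{proof}
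Consider a subsolution with $\sup(H+2\|R\|_1)<e-\gamma$, where $\gamma>0$. There is a continuous $q(t)>0$ such that the positive tensor $Q=R+(|R|+q)\mathrm{Id}$ satisfies
\[
H+\frac12\int\operatorname{tr}Q\,\mu=e-\gamma .
\]
Take $\chi\in C_c^\infty(0,T)$ with $0\le\chi\le1$. The tensor $\chi Q$ can be approximated in $C_tL^1$ by finite sums of tensors $a^2\partial_1\otimes\partial_1$, in various coordinates. To see this, smooth $\chi Q$, use a fine space-time partition of unity consisting of squares, freeze the coefficients on each piece, and diagonalize by a rotation of the coordinates.

Apply Lemma~\ref{lem:wave} once for each term, discard the multiple of the identity, and apply \eqref{rot}. By \eqref{roterr}, we get a subsolution for which
\[
\|\tilde R\|_1=(1-\chi)\|R\|_1,\qquad\tilde H=(1-\chi)H+\chi(e-\gamma),
\]
up to errors that are uniformly as small as we wish. In particular, $\sup(\tilde H+2\|\tilde R\|_1)<e$. The change of $(\psi,\theta)$ is arbitrarily small in $C([0,T];L^2)$, and that of $\theta$ is arbitrarily small in $H^1$ on any given compact subset of $(0,T)$. The initial state is unchanged. The final velocity is still $K$, and the final potential changes by an arbitrarily small rotation.

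Iterate with $\gamma_n\to0$, and with $\chi=1$ on compact intervals $I_n\supset I$ that exhaust $(0,T)$. Make the changes just listed summable, with sum less than $\eta$. The energies are bounded and the sets $v_j(I_n)$ are compact in $L^2$, so we can also arrange that
\[
|\langle v_{n+1}-v_n,v_j\rangle|\le2^{-n}\quad\text{on }I_n,\text{ for all }j\le n .
\]
Locally uniformly in $(0,T)$, we have $H_n\to e$ and $R_n\to0$, and $\theta_n$ converges in $H^1$. Hence $\|v_n\|_2$ converges. For $m>n$, the identity
\[
\|v_m-v_n\|_2^2=\|v_m\|_2^2-\|v_n\|_2^2-2\langle v_m-v_n,v_n\rangle
\]
then shows that $v_n$ converges in $L^2$, locally uniformly. The limit satisfies \eqref{weak} for $\xi\in\mathcal V$, and also for Killing fields because $\Pi v=K$. Weak continuity on $[0,T]$ and the end values follow from the energy bound and the convergence of $(\psi_n,\theta_n)$ in $C([0,T];L^2)$.
\end{proof}

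\begin{remark}\label{rem:cons}
Reconnection itself requires no change of the total energy. Take the merger of two islands in Proposition~\ref{prop:merge}, extend it by rest to a longer time interval, and apply \eqref{rot} with $K=0$. Proposition~\ref{prop:real} gives strongly continuous solutions of constant energy whose magnetic potential follows this merger to any accuracy in $H^1$.
\end{remark}

\section{Prescribed end states}\label{sec:end}
Two obstacles remain. The end velocities are only in $L^2$, and section~\ref{sec:ci} leaves an unwanted rotation.

\subsection{Reduction to a rigid rotation}

\begin{lemma}\label{lem:brake}
For every state $(v_0,\theta_0)$ and $0<\tau\le1$ there is a subsolution on $[0,\tau]$ that starts at this state and has $v(\tau)=\Pi v_0$.
\end{lemma}
\begin{proof}
Let $u\in\mathcal V$. We first find a smooth curve $w(t)\in\mathcal V$, with $w(0)=u$ and $w=0$ for $t\ge\tau$, and a smooth symmetric tensor $Q$ with $\langle\dot w,\xi\rangle=\langle Q,\Def\xi\rangle$ on $\mathcal V$, such that
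\begin{equation}\label{brake}
\sup_t\|w\|_2+\int_0^\tau\|\Def w\|_\infty\,dt+\tau\sup_t\|Q\|_1\le C\|u\|_2 .
\end{equation}
By homogeneity, assume that $\|u\|_2=1$. Let $M$ be the average of $\varrho_*$ against a smooth symmetric probability density on $\mathrm{SO}(3)$, so concentrated that $\|u-Mu\|_{C^1}\le1$. This operator is self-adjoint and smoothing, commutes with $\Def$, and is a contraction on every $L^p$. For even $p$, put
\[
\Phi(z)=\Big(1+\frac1{4\pi}\int|\Def Mz|^p\mu\Big)^{1/p}.
\]
Since $\Def M\colon L^2\to C^0$ is compact, we can choose $p$ so that $\|\Def Mz\|_\infty\le\Phi(z)+1$ whenever $\|z\|_2\le1$. H\"older's inequality gives $d\Phi(z)\xi=\langle N(z),\Def M\xi\rangle$ with $\|N(z)\|_1\le1$. Also $d\Phi(z)z\ge\Phi(z)-1\ge0$.

The gradient flow $\dot z=-\nabla\Phi(z)$, $z(0)=u$, in the $L^2$ closure of $\mathcal V$ therefore exists for all $t\ge0$ and satisfies
\[
\|z\|_2\le1,\qquad\int_0^1\Phi(z)\,dt\le\frac32,\qquad\langle M\dot z,\xi\rangle=-\langle M^2N(z),\Def\xi\rangle .
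\]
Take $w=\chi(t/\tau)(Mz+u-Mu)$ for a fixed cutoff $\chi$, and represent the term containing $\chi'$ by means of $\mathcal R$. This proves \eqref{brake}.

Now write $v_0-\Pi v_0=\sum_{k\ge0}u_k$, with $u_k\in\mathcal V$ and $\|u_k\|_2=O(4^{-k})$. Apply \eqref{brake} to $u_k$ with time $2^{-k}\tau$, and put $v=\Pi v_0+\sum w_k$. This field is continuous in $L^2$, smooth for $t>0$, and satisfies $\int_0^\tau\|\Def v\|_\infty dt<\infty$. The tensor $\sum Q_k$ is bounded in $L^1$.

The flow maps of $v$ from time $s>0$ to time $t$ are uniformly bi-Lipschitz, since $\Def v$ controls the stretching of tangent vectors. As $s\to0$, they converge in $L^2$, hence uniformly, to charts $\varphi_t$. Moreover, $\varphi_t\to\mathrm{id}$ as $t\to0$. Take $\theta=\theta_0\circ\varphi_t^{-1}$ and $R=\sum Q_k-S$.
\end{proof}

\subsection{Removal of the rotation}
The next lemma is an instance of the falling cat phenomenon.

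\begin{lemma}\label{lem:cat}
Every rotation is the time-one flow of a smooth field $u(t)\in\mathcal V$ that vanishes near $t=0$ and $t=1$. The $C^2$ norm of $u$ in $(t,x)$ can be taken uniformly bounded, and arbitrarily small for rotations close enough to the identity.
\end{lemma}
\begin{proof}
Let $z$ be the height, $\phi$ the longitude, and $f$ a nonzonal spherical harmonic of degree two. The fields $\xi_1=X_f$ and $\xi_2=X_{\partial_\phi f}$ lie in $\mathcal V$. They satisfy $\Pi[\xi_1,\xi_2]\ne0$, because $\int z\{f,\partial_\phi f\}\mu=\pm\int(\partial_\phi f)^2\mu$.

Let $\gamma(s)$ be the commutator of their flows at time $s$. The path $\gamma$ has velocity $\pm2s[\xi_1,\xi_2]+O(s^2)$. Applying \eqref{rot} with $K=0$ gives a path $\varrho(s)\gamma(s)$ with velocity in $\mathcal V$, and $\varrho(s)\ne\mathrm{id}$ for small $s>0$. Follow this path up to $s$, and then undo the four flows in $\gamma(s)$, conjugated by $\varrho(s)$. We arrive at $\varrho(s)$ with velocities in $\mathcal V$. After a fixed change of time they are $O(s)$ in $C^2$.

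The angle of $\varrho(s)$ takes all small values, and conjugation gives all axes. Any rotation is a power of a small one, with bounded exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:nec}. For sufficiency, put $K=\Pi v_0=\Pi v_1$. Choose $0<t_1<t_2<t_3<T$, with $t_1\le1$ and $T-t_3\le1$.

On $[0,t_1]$, Lemma~\ref{lem:brake} and Proposition~\ref{prop:real} give a weak solution from $(v_0,\theta_0)$ to a state $(K,\theta')$. The equations are invariant under $(t,v)\mapsto(-t,-v)$. So on $[t_3,T]$ there is likewise a weak solution from a state $(K,\theta'')$ to $(v_1,\theta_1)$. By Proposition~\ref{prop:nec}, $\theta'$ and $\theta''$ are equimeasurable.

On $[t_1,t_2]$, take the motion from $\theta'$ to $\theta''$ given by Theorem~\ref{thm:kin}, and apply \eqref{rot}. The result has bounded speed and velocity $K$ at both ends, so it is a subsolution. Proposition~\ref{prop:real} gives a weak solution from $(K,\theta')$ to a state with velocity $K$ whose potential is a rotation of $\theta''$.

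On $[t_2,t_3]$, choose times $t_2=s_0<s_1<\cdots$ that tend to $t_3$. Write $e^{tK}$ for the flow of $K$, and put $\theta''_n=\theta''\circ e^{(t_3-s_n)K}$. Suppose that the solution has reached $(K,\theta_n''\circ\varrho_n)$ at time $s_n$, for a rotation $\varrho_n$. By Lemma~\ref{lem:cat}, there is a field $u(t)\in\mathcal V$ on $[s_n,s_{n+1}]$ whose flow ends at $\varrho_n$. The velocity
\[
K+\big(e^{(t-s_n)K}\big)_*u(t)
\]
defines a subsolution from the current state to $(K,\theta''_{n+1})$. Proposition~\ref{prop:real} continues the weak solution to $(K,\theta''_{n+1}\circ\varrho_{n+1})$. We take $\varrho_{n+1}$ within $2^{-n}$ of the identity, and so close to it that the field $u$ on the next interval has $C^2$ norm at most one.

For all the subsolutions used, $H+2\|R\|_1$ is bounded by a constant that does not depend on $n$ or on the rotations that occur. We can therefore use the same energy $e$ throughout, for any $e$ above this constant. By \eqref{weak} and the energy bound, the pairings of the solution with smooth test functions are uniformly Lipschitz in time. Its states at the times $s_n$ converge to $(K,\theta'')$, so it converges weakly to that state as $t\uparrow t_3$.

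The pieces thus form a weak solution on $[0,T]$ with the prescribed end states. It is strongly continuous with energy $e$ outside the closed countable set $\{0,t_1,t_3,T\}\cup\{s_n:n\ge0\}$.
\end{proof}

\end{document}
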